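\documentclass[12pt,a4paper]{amsart}

\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\def \N {\mathbb N}
\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \E {\mathbb E}
\def \G {\mathcal G}
\def \Q {\mathcal Q}
\def \RR {\mathcal R}
\def \ZZ {\mathcal Z}
\def \g {\mathbf g}
\def \ep {\epsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\nn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title[Averages along generalized polynomials]{Multiple ergodic averages along generalized polynomials and nilsystems}
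\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that multiple ergodic averages along arbitrary integer valued generalized polynomials converge in $L^2$. This solves a problem which goes back to Bergelson and Leibman. The transformations need only generate a nilpotent group, the generalized polynomials may have several variables, and all F{\o}lner sequences give the same limit.

In addition, for one ergodic transformation and essentially distinct generalized polynomials of one variable, a pro-nilfactor of finite step is shown to be characteristic. For a weakly mixing system the limit is therefore the product of the integrals. Consequences for measurable and topological recurrence are derived. An example shows that the convergence lacks the uniformity known for ordinary polynomials.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the convergence of multiple ergodic averages whose iterates are generalized polynomials. These are the functions built from real polynomials by addition, multiplication and taking integer parts, such as $n\fl{\alpha n}$ or $\fl{\beta n^2\fl{\alpha n}}\fl{\gamma n}$.

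\medskip

Multiple ergodic averages first appeared in Furstenberg's proof of Szemer\'edi's theorem \cite{F77}. Their norm convergence was established by Host and Kra \cite{HK05} and by Ziegler \cite{Z}, who reduced the question to nilsystems. Polynomial iterates of one transformation were treated in the same way in \cite{HK05b, L05a}. By different methods Tao \cite{T08} obtained convergence for linear iterates of commuting transformations, and Walsh \cite{W} for polynomial iterates of transformations generating a nilpotent group. Zorin-Kranich \cite{ZK16} extended Walsh's theorem to arbitrary F{\o}lner sequences.

\medskip

Generalized polynomials are tied to nilsystems in another way. Bergelson and Leibman \cite{BL07} showed that every bounded generalized polynomial is obtained by evaluating a piecewise polynomial function along an orbit in a nilmanifold. With the spectral theorem they deduced a mean ergodic theorem along generalized polynomials for commuting unitary operators. The problem of extending it to multiple averages and to nilpotent groups goes back to their paper. The commuting case, namely the convergence of
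\begin{equation}\label{eq-comm}
\frac1N\sum_{n=1}^{N} f_1(T_1^{p_1(n)}x)\cdots f_\ell(T_\ell^{p_\ell(n)}x)
\end{equation}
for integer valued generalized polynomials $p_1,\ldots,p_\ell$, is one of the open problems collected by Frantzikinakis \cite{Fr16}.

\medskip

The closest earlier results concern special iterates or other modes of convergence. Koutsogiannis \cite{Ko18} proved the convergence of \eqref{eq-comm} when each $p_i$ is the integer part of a real polynomial. Bergelson, Leibman and Son \cite{BLS} characterized joint ergodicity along generalized linear functions. For the so-called admissible generalized polynomials, limits along IP-sets or idempotent ultrafilters and multiple recurrence were studied in \cite{BHM, BM10, ZK14}. Much recent work deals with integer parts of Hardy field functions; see \cite{DKKST, FK} and the survey \cite{Ku}. For arbitrary generalized polynomials, as far as we know, the convergence of \eqref{eq-comm} was open even for $\ell=2$ and $T_1=T_2$.

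\medskip

We solve the problem in full. Let $T_1,\ldots,T_r$ be invertible measure preserving transformations generating a nilpotent group, and let $p_{i,j}:\Z^d\to\Z$ be generalized polynomials. We show that for all bounded functions $f_1,\ldots,f_\ell$ and every F{\o}lner sequence $(\Phi_N)$ in $\Z^d$ the averages
$$
\frac1{|\Phi_N|}\sum_{n\in\Phi_N}\ \prod_{i=1}^{\ell}\big(T_1^{p_{i,1}(n)}\cdots T_r^{p_{i,r}(n)}\big)f_i
$$
converge in $L^2$, and that the limit does not depend on $(\Phi_N)$ (Theorem \ref{thm-main}).

For one ergodic transformation and essentially distinct generalized polynomials on $\Z$, we also show that the limit can be computed on a pro-nilfactor of finite step (Theorem \ref{thm-char}). In the weakly mixing case it is thus the product of the integrals. For admissible generalized polynomials the averages in Szemer\'edi's theorem have a positive limit (Proposition \ref{prop-pos}), and this leads to a topological recurrence theorem (Theorem \ref{thm-top}).

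\medskip

The convergence proof uses the reduction step of Walsh, in a soft form close to those of Tao \cite{T12} and Austin \cite{Au15}. That step replaces $n$ by $n+m$. As is familiar from \cite{BHM, BM10}, such a shift lowers the degree of a generalized polynomial only after the carries $\fl{a+b}-\fl a-\fl b$ have been fixed. The carries depend on $m$, and one has to let $m$ tend to infinity before $n$ does. Walsh deals with this order of limits by estimates which are uniform over all polynomials of a given degree. For generalized polynomials and general F{\o}lner sequences such estimates are false, as Section \ref{sec-ex} shows.

\medskip

We get around this with an argument resembling one in the study of regional proximality along arithmetic progressions by Glasner, Huang, Shao and Ye \cite{GHSY}. They use the unique ergodicity of a distal system to identify an abstractly given measure with one built from Haar measures, and so obtain a geometric description of almost every fibre. Here the abstract measure is the limiting distribution of the shift $m$. The carries are read off from a nilsystem, and unique ergodicity identifies the image of that distribution with a Haar measure. It follows that \emph{almost every} limit of the carries is again read off from a nilsystem (Proposition \ref{prop-slice}), and this is enough for the induction. The passage from characteristic factors to topological recurrence in Theorem \ref{thm-top} is taken from \cite{GHSY}.

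\medskip

We close the introduction with a problem that remains.

\begin{conj}
Let $0,p_1,\ldots,p_\ell$ be essentially distinct integer valued generalized polynomials on $\Z$. If the mean of $\mu(A\cap T^{-p_1(n)}A\cap\cdots\cap T^{-p_\ell(n)}A)$ is positive for all sets $A$ of positive measure in ergodic nilsystems, then the same holds in all measure preserving systems.
\end{conj}

By Theorem \ref{thm-char}, what is missing is the passage to inverse limits.

\section{Preliminaries}

\subsection{Averages and means}

All functions are real valued unless another range is specified. The average over a finite set $\Phi$ is written $\E_{n\in\Phi}$. An {\em invariant mean} on $\Z^a$ is a positive translation invariant linear functional $\nu$ on $\ell^\infty(\Z^a)$ with $\nu(1)=1$. We write $\nu_n u(n)$ for $\nu(u)$ and $\nu(E)$ for $\nu(1_E)$. If $\nu,\nu'$ are invariant means on $\Z$, then $u\mapsto\nu_n\nu'_m u(n,m)$ and $u\mapsto\nu'_m\nu_n u(n,m)$ are invariant means on $\Z^2$.

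A bounded function $u$ on $\Z^a$ has {\em mean} $\alpha$ if its averages along every F{\o}lner sequence tend to $\alpha$. Equivalently, $\nu(u)=\alpha$ for every invariant mean $\nu$. The {\em density} of a set is the mean of its indicator function, when this exists.

\subsection{Automorphisms and ultrapowers}

An {\em automorphism} of a probability space $(X,\mu)$ is an automorphism of the algebra $L^\infty(\mu)$ which preserves the integral. It extends to an invertible isometry of $L^2(\mu)$. An invertible measure preserving transformation $T$ is identified with $f\mapsto f\circ T$.

Let $I$ be a countable set and $\beta I$ the compact space of ultrafilters on $I$. For a bounded function $u$ on $I$, the function $\omega\mapsto\lim_{\iota\to\omega}u(\iota)$ is continuous on $\beta I$. Fix $\omega\in\beta I$. The uniformly bounded families $(f_\iota)_{\iota\in I}$ in $L^\infty(\mu)$, taken modulo those with $\lim_{\iota\to\omega}\|f_\iota\|_2=0$, form the algebra $L^\infty(\mu_\omega)$ of a probability space $(X_\omega,\mu_\omega)$, called the {\em ultrapower}. The integral of the class of $(f_\iota)$ is $\lim_{\iota\to\omega}\int f_\iota\,d\mu$. Any family $(T_\iota)_{\iota\in I}$ of automorphisms of $X$ acts coordinatewise and induces an automorphism of $X_\omega$.

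\subsection{Generalized polynomials}

Write $\{t\}=t-\fl t$. The {\em generalized polynomials} on $\Z^a$ form the smallest algebra of functions which contains the real polynomials and contains $\fl u$ whenever it contains $u$. A {\em generalized polynomial sequence} in a group $G$ is a map
$$g:\Z^d\to G,\qquad g(n)=T_1^{p_1(n)}\cdots T_r^{p_r(n)},$$
where $T_j\in G$ and the $p_j$ are integer valued generalized polynomials.

A {\em GP-set} is a set whose indicator function is a generalized polynomial. The GP-sets form a Boolean algebra. The zero set of any generalized polynomial $u$ is a GP-set (cf. \cite{BK}), because
\begin{equation}\label{eq-zero}
1_{u=0}=\big\lfloor 1-\{u\}\big\rfloor\cdot\big\lfloor 1-\{\sqrt2\,u\}\big\rfloor .
\end{equation}
Since $\fl u=u-\{u\}$, an induction shows that every generalized polynomial on $\Z$ can be written as
\begin{equation}\label{eq-exp}
u(n)=\sum_{j=0}^{D}b_j(n)\,n^j
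\end{equation}
with bounded generalized polynomials $b_0,\ldots,b_D$.

\subsection{Nilmanifolds and nilsystems}

A {\em nilmanifold} is a quotient $M=H/\Lambda$ of a nilpotent Lie group by a discrete cocompact subgroup. It is a compact real analytic manifold. A homomorphism $\phi:\Z^a\to H$ defines an action of $\Z^a$ on $M$ by translations, and $(M,\phi)$ is called a {\em nilsystem}.

\begin{thm}\cite{L05b}\label{thm-L}
Let $(M,\phi)$ be a nilsystem and $x\in M$. The orbit closure $Y$ of $x$ equals $H'x$ for a closed subgroup $H'$ of $H$. The action on $Y$ is uniquely ergodic, and its invariant measure is the Haar measure $m_Y$.
\end{thm}

In particular $Y$ is a compact analytic submanifold of $M$, and in charts $m_Y$ has the same null sets as Lebesgue measure.

Mal'cev coordinates give, for each connected component of $M$, an analytic covering map from some $\R^k$ which is a bijection on $[0,1)^k$. A function on $M$ is {\em piecewise polynomial} if, for each component, this cube splits into finitely many sets defined by polynomial equations and inequalities, on each of which the function is a polynomial.

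\begin{thm}\cite[Theorem A]{BL07}\label{thm-BL}
For every bounded generalized polynomial $u$ on $\Z^a$ there are a nilsystem $(M,\phi)$, a point $x\in M$ and a piecewise polynomial function $f$ on $M$ such that $u(n)=f(\phi(n)x)$ for all $n\in\Z^a$.
\end{thm}

\subsection{Seminorms and pro-nilfactors}

Let $(X,\mu,T)$ be an ergodic system on a standard probability space. The Host--Kra seminorms of $f\in L^\infty(\mu)$ are given by
$$\nn f_1=\Big|\int f\,d\mu\Big|,\qquad \nn f_{s+1}^{2^{s+1}}=\lim_{H\to\infty}\E_{|h|\le H}\nn{f\cdot T^hf}_s^{2^s}.$$
They are nondecreasing in $s$.

\begin{thm}\cite{HK05}\label{thm-HK}
For every $s\in\N$ there is a factor $(Z_s,\ZZ_s,\mu_s,T)$, which is an inverse limit of $s$-step nilsystems, such that $\nn f_{s+1}=0$ if and only if $\E(f|\ZZ_s)=0$. It is trivial when $T$ is weakly mixing.
\end{thm}

\section{Nil-colourings and their slices}

In this section we introduce the class of functions to which the carries belong, and we show that it is closed under almost all limits of slices.

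\subsection{Definition and first properties}

\begin{de}
A function $f$ on a nilmanifold is {\em piecewise analytic} if every point has an open neighbourhood $U$ with the following property. There are finitely many analytic functions on $U$ such that, on each subset where all their signs ($+$, $-$ or $0$) are fixed, $f$ agrees with a function analytic on $U$.

A {\em nil-colouring} of $\Z^a$ is a map $K(n)=f(\phi(n)x)$, where $(M,\phi)$ is a nilsystem, $x\in M$, and $f$ is piecewise analytic and takes finitely many values. We identify any finite set of colours with a subset of $\R$.
\end{de}

Piecewise polynomial functions are piecewise analytic. Indeed, only finitely many sheets of the Mal'cev covering over a small open set meet the unit cube, and the coordinates on each sheet are analytic. If $f$ is piecewise analytic and $J$ is an interval or a point, then $1_{f\in J}$ is locally determined by the signs of finitely many analytic functions, so it is piecewise analytic too.

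\begin{lem}\label{lem-an}
Let $f$ be piecewise analytic on $M$, and let $Y$ be the orbit closure of a point $x$ in a nilsystem $(M,\phi)$. Then:
\begin{enumerate}
\item the restriction $f|_Y$ is bounded, and is continuous at $m_Y$-almost every point;
\item $m_Y(f=t)>0$ for only finitely many $t\in\R$;
\item the function $n\mapsto f(\phi(n)x)$ has mean $\int f\,dm_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $Y$ by finitely many connected relatively open sets $V$, each having its closure in a neighbourhood $U$ as in the definition. Boundedness is then clear. An analytic function on $V$ either vanishes identically or has a relatively closed zero set of measure zero. So all the relevant signs are locally constant on an open subset of $V$ of full measure, which gives (1). If $m_Y(f=t)>0$, then one of the finitely many analytic functions representing $f$ is identically $t$ on one of the sets $V$. This gives (2). By Theorem \ref{thm-L} the empirical measures of the orbit along any F{\o}lner sequence converge to $m_Y$, so (3) follows from (1).
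\end{proof}

\begin{lem}\label{lem-basic}
\begin{enumerate}
\item Any function of finitely many nil-colourings of $\Z^a$ is a nil-colouring. So is the composition of a nil-colouring with a homomorphism $\Z^{a'}\to\Z^a$.
\item Every nil-colouring has a mean.
\item The indicator function of a GP-set is a nil-colouring. In particular every GP-set has a density.
\item Let $b$ be a bounded generalized polynomial. Only finitely many level sets of $b$ have positive density, and the density of $\{n:0<|b(n)|<\ep\}$ tends to $0$ as $\ep\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take the product of the nilsystems, or compose $\phi$ with the homomorphism. Part (2) is Lemma \ref{lem-an}(3), and (3) follows from Theorem \ref{thm-BL}. For (4), write $b(n)=f(\phi(n)x)$ by Theorem \ref{thm-BL}. If $J$ is an interval or a point, the density of $\{n:b(n)\in J\}$ is $m_Y(f\in J)$. Now use Lemma \ref{lem-an}(2) and the countable additivity of $m_Y$.
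\end{proof}

\subsection{Limits of slices}\label{sub-slice}

Let $(\Psi_r)_{r\in\N}$ be a F{\o}lner sequence in $\Z^d$ and put
$$I=\{(r,m):r\in\N,\ m\in\Psi_r\}.$$
Let $\lambda_r$ be the uniform probability measure on $\{r\}\times\Psi_r$. Let $\lambda$ be a weak$^*$ cluster point of the sequence $(\lambda_r)$ among the Radon probability measures on $\beta I$.

\begin{prop}\label{prop-slice}
Let $K$ be a nil-colouring of $\Z^a\times\Z^d$. Then for $\lambda$-almost every $\omega\in\beta I$ the function
$$K_\omega(n)=\lim_{(r,m)\to\omega}K(n,m)$$
is a nil-colouring of $\Z^a$.
\end{prop}

\begin{proof}
Write $K(n,m)=f(\phi(n,0)\phi(0,m)x)$, and let $Y$ be the closure of $\{\phi(0,m)x:m\in\Z^d\}$. The map
$$\pi:\beta I\to Y,\qquad \pi(\omega)=\lim_{(r,m)\to\omega}\phi(0,m)x$$
is continuous. It sends $\lambda_r$ to the empirical measure of the orbit of $x$ along $\Psi_r$. By unique ergodicity these measures converge to $m_Y$, and hence $\pi_*\lambda=m_Y$.

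For each $n$ the function $f_n(y)=f(\phi(n,0)y)$ is piecewise analytic. By Lemma \ref{lem-an} there is a Borel set $Y_0\subset Y$ of full measure at whose points all the restrictions $f_n|_Y$, $n\in\Z^a$, are continuous. For $\lambda$-almost every $\omega$ we have $\pi(\omega)\in Y_0$. Since the points $\phi(0,m)x$ lie in $Y$, for such $\omega$ we get
$$K_\omega(n)=f(\phi(n,0)\pi(\omega))\quad\text{for all } n\in\Z^a.$$
This is a nil-colouring.
\end{proof}

\section{Reduction of generalized polynomial sequences}

In this section we show that, once the carries are fixed, finitely many of Walsh's reductions remove any family of generalized polynomial sequences in a nilpotent group.

\subsection{Schemes and carries}

\begin{de}
A {\em scheme} is a list $y=(y_1,\ldots,y_r)$ of functions on $\Z^d$, together with integers $w_1,\ldots,w_r\ge0$ and real polynomials $Q_j$ of weighted degree at most $w_j$, such that
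$$y_j(n)=\fl{Q_j(n,y_1(n),\ldots,y_{j-1}(n))},\qquad 1\le j\le r.$$
Here the coordinates of $n$ have weight $1$, and the variable $y_i$ has weight $w_i$.
\end{de}

Variables of weight $0$ are constant functions, and two schemes can be concatenated. By induction, every generalized polynomial is a real polynomial in $n$ and the variables of some scheme. An integer valued one equals its integer part, so it is itself a variable of some scheme.

Let $y$ be a scheme, $m\in\Z^d$ and $c\in\{0,1\}^r$. Define functions $z^{m,c}=(z_1,\ldots,z_r)$ of $n$ recursively. If $w_j=0$, put $z_j=0$. Otherwise put
\begin{equation}\label{eq-z}
z_j=\big\lfloor Q_j(n+m,y_1+z_1,\ldots,y_{j-1}+z_{j-1})-Q_j(n,y_1,\ldots,y_{j-1})+c_j\big\rfloor
\end{equation}
and give $z_j$ the weight $w_j-1$.

\begin{lem}\label{lem-shift}
\begin{enumerate}
\item If a polynomial $R$ has weighted degree at most $k$, where $k\ge1$, then $R(n+m,y+z)-R(n,y)$ has weighted degree at most $k-1$ in $n,y,z$. In particular, $y$ followed by the $z_j$ with $w_j\ge1$ is a scheme.
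\item For all $n,m\in\Z^d$ there is $c\in\{0,1\}^r$ such that $y(n+m)=y(n)+z^{m,c}(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each monomial of the difference arises from a monomial of $R$ by replacing at least one factor $n_i$ or $y_j$ by $m_i$ or $z_j$. Each replacement lowers the weight by one.

(2) Note that $z_j$ depends on $c$ only through $c_1,\ldots,c_j$. Suppose that $c_1,\ldots,c_{j-1}$ have been chosen so that the first $j-1$ coordinates agree. If $w_j=0$, then $y_j$ is constant and the $j$-th coordinates agree as well. Otherwise $y_j(n)=\fl a$, $z_j(n)=\fl b+c_j$ and $y_j(n+m)=\fl{a+b}$ for certain reals $a,b$. Take $c_j=\fl{a+b}-\fl a-\fl b\in\{0,1\}$.
\end{proof}

We call the scheme in (1) the {\em $(m,c)$-extension} of $y$. The lexicographically first $c$ satisfying (2) is the {\em carry} of $y$ at $(n,m)$.

\subsection{A game}

The induction of Bergelson \cite{B87}, in the order used by Walsh \cite{W}, will be needed in two settings. We therefore state it as a game.

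Let $(\Omega,\rho)$ be an ultrametric space with integer distances, and let $o\in\Omega$. A {\em position} is a finite set $\Q\subset\Omega$ containing $o$. In a {\em move} the player picks $q\in\Q\setminus\{o\}$. For each $p\in\Q\setminus\{q\}$ the opponent then supplies a point $p'$ with
\begin{equation}\label{eq-game}
\rho(p,p')<\rho(p,q),
\end{equation}
enlarging $\Omega$ if desired. The new position is $\{p,p':p\in\Q\setminus\{q\}\}$.

\begin{lem}\label{lem-game}
Let $k\ge0$. The player can reach a position all of whose points are within distance $k$ of $o$, while picking only points at distance greater than $k$ from $o$. The number of moves, and hence the size of the final position, is bounded in terms of the size and diameter of the initial position.
\end{lem}

\begin{proof}
Balls are closed and are specified by a centre and a radius, so they keep their meaning when $\Omega$ grows. A ball is {\em occupied} if it meets the current position. By \eqref{eq-game} we always have $\rho(p',q)=\rho(p,q)$.

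Let $B$ be a ball of radius $j\ge1$, and consider a move at $q\in B$. If $p'\in B$, then $\rho(p,q)\le j$, so $\rho(p,p')\le j-1$. Thus
\begin{itemize}
\item[$(*)$] a move in $B$ leaves every unoccupied ball of radius $j-1$ in $B$ unoccupied.
\end{itemize}

We claim that a ball $B$ of radius $j$ which does not contain $o$ can be vacated by moves in $B$. For $j=0$ one move suffices, since $p'\ne q$. For $j\ge1$, vacate in turn the finitely many occupied balls of radius $j-1$ in $B$. This is possible by induction, and by $(*)$ it vacates $B$.

Now suppose that the position lies in the ball of radius $j>k$ about $o$. It stays there after any move. Vacate in turn the occupied balls of radius $j-1$ which do not contain $o$. All points picked are at distance $j$ from $o$, and by $(*)$ the resulting position lies in the ball of radius $j-1$ about $o$. Repeat until the radius is $k$. A move at most doubles the size of the position, so the same inductions bound the number of moves.
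\end{proof}

\subsection{Reduction trees}

A {\em tuple} over a probability space $X$ is a list $\g=(g_0,\ldots,g_\ell)$ of maps from $\Z^d$ to the automorphism group of $X$, with $g_0\equiv{\rm id}$. We call $\ell$ its length. For $m\in\Z^d$ and $0\le i<\ell$ put, following \cite{W},
$$g_i^{(m)}(n)=g_\ell(n)\,g_\ell(n+m)^{-1}\,g_i(n+m).$$
The $2\ell$ maps $g_i$ and $g_i^{(m)}$, $0\le i<\ell$, form the {\em $m$-reduction} of $\g$.

\begin{de}\label{de-tree}
Let $C$ be a finite set. A {\em history} of length $t$ is a word $h=(m_1,c_1,\ldots,m_t,c_t)$ with $m_i\in\Z^d$ and $c_i\in C$. A {\em reduction tree} of depth $k$ over $X$ consists of tuples $\g^h$, for the histories of length at most $k$, and maps $\kappa^{h,m}:\Z^d\to C$, for the histories of length less than $k$ and $m\in\Z^d$, subject to the following conditions.
\begin{enumerate}
\item The length of $\g^h$ depends only on the length $t$ of $h$, and it is zero exactly when $t=k$.
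\item Each member of the $m$-reduction of $\g^h$ coincides on $\{n:\kappa^{h,m}(n)=c\}$ with some member of $\g^{h,m,c}$.
\item For fixed $t<k$ and $c_1,\ldots,c_t$, the map $(n,m_1,\ldots,m_t,m)\mapsto\kappa^{h,m}(n)$ is a nil-colouring.
\end{enumerate}
The tuple attached to the empty history is the {\em root}.
\end{de}

The definition puts no arithmetic condition on the maps $g_i^h$ themselves. This is what will allow us to pass to ultrapowers.

\begin{prop}\label{prop-tree}
Let $G$ be a nilpotent group of automorphisms of $X$. Any finitely many generalized polynomial sequences $\Z^d\to G$ are members of the root of some reduction tree.
\end{prop}

\begin{proof}
Choose a scheme $y=(y_1,\ldots,y_r)$ and elements $T_1,\ldots,T_r\in G$ such that each given sequence is a product of some of the sequences $T_j^{y_j(n)}$. For this we repeat variables when necessary, and put $T_j={\rm id}$ for auxiliary ones. Let $w$ be the largest weight, and let $G$ be $s$-step nilpotent.

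\medskip
\noindent{\bf Step 1}: A filtered group.

\medskip
Let $\G$ be the free $s$-step nilpotent group on symbols $\tau_{j,A}$, where $1\le j\le r$, $A\subset\N$ and $|A|\le w$. Put $\tau_{j,A}=1$ if $|A|>w$. Write $[t]=\{1,\ldots,t\}$, and let $\G^{(t)}$ be generated by the $\tau_{j,A}$ with $A\subset[t]$. For $t\ge1$ let $\sigma_t$ be the endomorphism of $\G$ which satisfies
$$\sigma_t(\tau_{j,A})=\tau_{j,A}\,\tau_{j,A\cup\{t\}}\quad\text{for }A\subset[t-1]$$
and fixes the other generators.

Call a chain of subgroups $\G=\G_1\supset\G_2\supset\cdots$ {\em adapted} if $[\G_i,\G_{i'}]\subset\G_{i+i'}$ and $\tau_{j,A}\in\G_{|A|+1}$ for all indices. One adapted chain is obtained by taking for $\G_i$ the $\lceil i/(w+1)\rceil$-th term of the lower central series. The termwise intersection of all adapted chains is adapted, and from now on $(\G_i)$ denotes this smallest one. Thus $\G_L=\{1\}$ for $L=s(w+1)+1$.

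We claim that
\begin{equation}\label{eq-unip}
P^{-1}\sigma_t(P)\in\G_{i+1}\quad\text{for all }P\in\G_i .
\end{equation}
Let $\G_i'$ be the set of $P\in\G_i$ for which this holds. It is a subgroup because $\G_{i+1}$ is normal. These subgroups decrease, and $\tau_{j,A}\in\G'_{|A|+1}$, so $\G_1'=\G$. If $P\in\G'_i$ and $Q\in\G'_{i'}$, then $\sigma_t[P,Q]=[Pu,Qv]$ with $u\in\G_{i+1}$ and $v\in\G_{i'+1}$, and this is congruent to $[P,Q]$ modulo $\G_{i+i'+1}$. Hence $(\G_i')$ is adapted, and minimality gives \eqref{eq-unip}.

\medskip
\noindent{\bf Step 2}: The game in $\G$.

\medskip
Let $\rho(P,Q)$ be the least $j\ge0$ with $P^{-1}Q\in\G_{L-j}$. This is an ultrametric on $\G$. Take $o=1$. The initial position $\Q_0$ consists of $1$ and the words in the $\tau_{j,\emptyset}$ corresponding to the given sequences. If the player picks $q$ at the $t$-th move, let the opponent answer with
$$p'=q\,\sigma_t(q^{-1}p).$$
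Then $p^{-1}p'=(q^{-1}p)^{-1}\sigma_t(q^{-1}p)$, so \eqref{eq-game} follows from \eqref{eq-unip}. Lemma \ref{lem-game} yields positions $\Q_0,\ldots,\Q_k$ with $\Q_k=\{1\}$ and $\Q_t\subset\G^{(t)}$. List each $\Q_t$ with $1$ first and, for $t<k$, with the next point picked last.

\medskip
\noindent{\bf Step 3}: Evaluation.

\medskip
Let $C=\{0,1\}^{r2^k}$. For a history $h$ of length $t\le k$, let $y^h$ be the scheme obtained from $y$ by taking the $(m_1,c_1)$-, \ldots, $(m_t,c_t)$-extensions in turn. Surplus coordinates of the $c_i$ are ignored, and carries are padded with zeros. Name the variables $y^h_{j,A}$, $A\subset[t]$, so that $y^h_{j,\emptyset}=y_j$ and the new variable attached to $y^h_{j,A}$ in the $i$-th extension is $y^h_{j,A\cup\{i\}}$. Then $y^h_{j,A}$ has weight $w_j-|A|$. Put $y^h_{j,A}=0$ if $|A|>w_j$.

Define homomorphisms $e^h_n:\G^{(t)}\to G$ by
$$e^h_n(\tau_{j,A})=T_j^{\,y^h_{j,A}(n)}.$$
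Let $\g^h$ be the list of the maps $n\mapsto e_n^h(p)$, $p\in\Q_t$, and let $\kappa^{h,m}(n)$ be the carry of $y^h$ at $(n,m)$. The root contains the given sequences, and condition (1) of Definition \ref{de-tree} is clear.

The homomorphism $e_n^{h,m,c}$ extends $e_n^h$. If $\kappa^{h,m}(n)=c$, then
$$e_n^{h,m,c}\circ\sigma_{t+1}=e^h_{n+m}\quad\text{on }\G^{(t)},$$
since on generators this is the defining property of the carry. For such $n$,
$$e_n^{h,m,c}(p')=e^h_n(q)\,e^h_{n+m}(q)^{-1}\,e^h_{n+m}(p).$$
This proves condition (2).

Finally fix $c_1,\ldots,c_t$. By \eqref{eq-z}, the coefficients of the polynomials defining $y^h$ are polynomials in $m_1,\ldots,m_t$. So each $y^h_{j,A}(n)$ is a generalized polynomial of $(n,m_1,\ldots,m_t)$. The level sets of the map in condition (3) are therefore Boolean combinations of zero sets of generalized polynomials. By \eqref{eq-zero} and Lemma \ref{lem-basic}, that map is a nil-colouring.
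\end{proof}

\section{The averages converge along every F{\o}lner sequence}

In this section we prove the convergence theorem by induction on the depth of a reduction tree.

\begin{prop}\label{prop-conv}
Let $(g_0,\ldots,g_\ell)$ be the root of a reduction tree over $(X,\mu)$. Let $v$ be a nil-colouring of $\Z^d$ and $f_0,\ldots,f_\ell\in L^\infty(\mu)$. Then for every F{\o}lner sequence $(\Phi_N)$ in $\Z^d$ the averages
$$\E_{n\in\Phi_N}\ v(n)\prod_{i=0}^\ell g_i(n)f_i$$
converge in $L^2(\mu)$.
\end{prop}

\begin{proof}
We use induction on the depth $k$, for all probability spaces at once. If $k=0$, then $\ell=0$ and the assertion is Lemma \ref{lem-basic}(2).

Let $k\ge1$, so that $\ell\ge1$. We may assume that $f_0=1$ and that $v$ and the $f_i$ are bounded by $1$. Define contractions $A_N$ of $L^2(\mu)$ by
$$A_Nf=\E_{n\in\Phi_N}\ v(n)\Big(\prod_{i=1}^{\ell-1}g_i(n)f_i\Big)\,g_\ell(n)f .$$
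Their adjoints are
$$A_N^*b=\E_{m\in\Phi_N}\ v(m)\,g_\ell(m)^{-1}\Big(b\prod_{i=1}^{\ell-1}g_i(m)f_i\Big).$$
Let $\mathcal D$ be the set of all weak limits of sequences $A^*_{N_r}b_r$, where $N_r\to\infty$ and $|b_r|\le1$. The functions $f$ for which $A_Nf$ converges form a closed subspace of $L^2(\mu)$. It suffices to show that this subspace contains $\mathcal D^\perp$ and $\mathcal D$.

\medskip
\noindent{\bf Step 1}: If $f\perp\mathcal D$, then $A_Nf\to0$.

\medskip
Let $b_N$ be the sign of $A_Nf$, so that $\|A_Nf\|_1=\langle f,A_N^*b_N\rangle$. Every subsequence of $(A_N^*b_N)$ has a further subsequence converging weakly to an element of $\mathcal D$. Hence $\|A_Nf\|_1\to0$. For any bounded $f'$ we have
$$\|A_Nf\|_2^2\le\|f'\|_\infty\|A_Nf\|_1+\|f\|_2\,\|f-f'\|_2 ,$$
and so $\|A_Nf\|_2\to0$.

\medskip
\noindent{\bf Step 2}: An estimate for $D\in\mathcal D$.

\medskip
Let $D$ be the weak limit of $A_{N_r}^*b_r$. Put $\Psi_r=\Phi_{N_r}$, and let $I$, $\lambda_r$ and $\lambda$ be as in Subsection \ref{sub-slice}. For $(r,m)\in I$ and $n\in\Z^d$ set
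$$u_{r,m}(n)=v(n)\,v(n+m)\cdot g_0^{(m)}(n)b_r\cdot\prod_{i=1}^{\ell-1}\big(g_i(n)f_i\cdot g_i^{(m)}(n)f_i\big).$$
Fix $n$. By the F{\o}lner property, replacing $m$ by $n+m$ in the summand of $A_{N_r}^*b_r$ causes an error which tends to $0$ as $r\to\infty$. Therefore
\begin{equation}\label{eq-weak}
\E_{m\in\Psi_r}u_{r,m}(n)\longrightarrow v(n)\Big(\prod_{i=1}^{\ell-1}g_i(n)f_i\Big)\,g_\ell(n)D\quad\text{weakly as }r\to\infty .
\end{equation}

For $\omega\in\beta I$ let $u_\omega(n)\in L^\infty(\mu_\omega)$ be the class of the family $(u_{r,m}(n))_{(r,m)\in I}$. For $N,N'\in\N$ put
$$\Delta_{N,N'}(\omega)=\big\|\E_{n\in\Phi_N}u_\omega(n)-\E_{n\in\Phi_{N'}}u_\omega(n)\big\|_{L^2(\mu_\omega)} .$$
This is the limit along $\omega$ of the same expression for $u_{r,m}$. So $\Delta_{N,N'}$ is continuous on $\beta I$ and bounded by $2$. By \eqref{eq-weak}, the weak lower semicontinuity of the norm and the triangle inequality,
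\begin{equation}\label{eq-osc}
\|A_ND-A_{N'}D\|_2\le\liminf_{r\to\infty}\int\Delta_{N,N'}\,d\lambda_r\le\int\Delta_{N,N'}\,d\lambda .
\end{equation}

\medskip
\noindent{\bf Step 3}: For $\lambda$-almost every $\omega$, the averages $\E_{n\in\Phi_N}u_\omega(n)$ converge.

\medskip
Fix $\omega\in\beta I$ and $c\in C$. For a history $h$ of length at most $k-1$, let $\g^{\omega,c,h}$ be the tuple over $X_\omega$ induced by the family $(\g^{m,c,h})_{(r,m)\in I}$. For $h$ of length less than $k-1$ and $m'\in\Z^d$ put
$$\kappa^{\omega,c,h,m'}(n)=\lim_{(r,m)\to\omega}\kappa^{m,c,h,m'}(n).$$
As $h$ varies, these data satisfy conditions (1) and (2) of Definition \ref{de-tree} with depth $k-1$. For (2), note that the index of the member provided by that condition ranges over a finite set, so it is constant on some set in $\omega$. Moreover, for each $n$ the colour $\kappa^{m,c,h,m'}(n)$ equals its limit on some set in $\omega$. The required equality at $n$ thus holds on a set in $\omega$, and hence in the ultrapower.

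Put also
$$\kappa^\omega(n)=\lim_{(r,m)\to\omega}\kappa^m(n),\qquad v_\omega(n)=\lim_{(r,m)\to\omega}v(n+m),$$
where $\kappa^m$ belongs to the empty history. Apply Proposition \ref{prop-slice} to $(n,m)\mapsto v(n+m)$ and to the finitely many nil-colourings in condition (3), taking the limit in the first shift. We find that for $\lambda$-almost every $\omega$ the functions $v_\omega$ and $\kappa^\omega$ are nil-colourings, and the data above satisfy condition (3) for every $c$.

Fix such an $\omega$. Then each $\g^{\omega,c}$ is the root of a reduction tree of depth $k-1$ over $X_\omega$. Pass to the limit in condition (2) for the empty history, as above, and multiply together the functions which are acted on by the same member of $\g^{\omega,c}$. This gives
$$u_\omega(n)=\sum_{c\in C}v(n)\,v_\omega(n)\,1_{\kappa^\omega(n)=c}\ \prod_i g_i^{\omega,c}(n)F_{c,i},$$
with $F_{c,i}\in L^\infty(\mu_\omega)$ independent of $n$. Each $F_{c,i}$ is a product, possibly empty, of some of $f_1,\ldots,f_{\ell-1}$ and the class of $(b_r)$. The scalar factor in each term is a nil-colouring by Lemma \ref{lem-basic}(1). So the induction hypothesis applies to every term, and Step 3 is proved.

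\medskip
Now let $N_j,N_j'\to\infty$. By Step 3, $\Delta_{N_j,N_j'}\to0$ $\lambda$-almost everywhere. By \eqref{eq-osc} and dominated convergence, $\|A_{N_j}D-A_{N_j'}D\|_2\to0$. Thus $(A_ND)$ is a Cauchy sequence, and the induction is complete.
\end{proof}

We arrive at the main result of the paper.

\begin{thm}\label{thm-main}
Let $G$ be a nilpotent group of automorphisms of a probability space $(X,\mu)$, let $g_1,\ldots,g_\ell:\Z^d\to G$ be generalized polynomial sequences, and let $f_1,\ldots,f_\ell\in L^\infty(\mu)$. Then there is $F\in L^\infty(\mu)$ such that
$$\lim_{N\to\infty}\Big\|\frac1{|\Phi_N|}\sum_{n\in\Phi_N}g_1(n)f_1\cdots g_\ell(n)f_\ell-F\Big\|_{L^2(\mu)}=0$$
for every F{\o}lner sequence $(\Phi_N)$ in $\Z^d$.
\end{thm}

\begin{proof}
Convergence along each F{\o}lner sequence follows from Propositions \ref{prop-tree} and \ref{prop-conv} with $v=1$. Two F{\o}lner sequences can be interleaved to form a third, so all the limits agree.
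\end{proof}

\begin{rem}
Let $g$ be a generalized polynomial sequence in a nilpotent group of unitary operators. The underlying real representation is the first chaos of a Gaussian action, and for $\ell=1$ Theorem \ref{thm-main} extends to $L^2$ by density. Hence $\E_{n\in\Phi_N}g(n)$ converges strongly. This is the nilpotent version of the mean ergodic theorem of \cite{BL07}.
\end{rem}

\section{For one transformation a pro-nilfactor is characteristic}

In this section we locate the limit for a single transformation, and then turn to recurrence. In the first two subsections $d=1$, the system $(X,\mu,T)$ is ergodic, and $\nu$ is a fixed invariant mean on $\Z$. We call $E\subset\Z$ {\em positive} if $\nu(E)>0$.

\subsection{Two lemmas}

Let $F$ and $F_n$, $n\in\Z$, lie in the unit ball of a real Hilbert space. We use van der Corput's inequality in the form
\begin{equation}\label{eq-vdc}
\big(\nu_n|\langle F,F_n\rangle|\big)^2\le\frac1H\sum_{|m|<H}\nu_n|\langle F_n,F_{n+m}\rangle|,\qquad H\in\N .
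\end{equation}
To see it, change the signs of the $F_n$ so that $\langle F,F_n\rangle\ge0$, replace $F_n$ by $\E_{1\le h\le H}F_{n+h}$, and apply the Cauchy--Schwarz inequality.

Estimates of the following kind are well known; see for instance \cite{Fr10}.

\begin{lem}\label{lem-lin}
Let $r\ge0$ and $c_1,\ldots,c_r\in\R\setminus\{0\}$. There is a constant $C$ such that
$$\nu_n\Big|\int f\prod_{i=1}^rT^{\fl{c_in}}f_i\,d\mu\Big|\le C\,\nn f_{r+1}$$
whenever $f,f_1,\ldots,f_r$ are bounded by $1$.
\end{lem}

\begin{proof}
The case $r=0$ is clear. Let $r\ge1$ and $q_i(n)=\fl{c_in}$. Apply \eqref{eq-vdc} with $F=f_r$ and $F_n=T^{-q_r(n)}(f\prod_{i<r}T^{q_i(n)}f_i)$. We have
$$\langle F_n,F_{n+m}\rangle=\int(f\cdot T^{e_0}f)\prod_{i=1}^{r-1}T^{q_i(n)}(f_i\cdot T^{e_i}f_i)\,d\mu ,$$
where $e_0=q_r(n)-q_r(n+m)$ and $e_i=e_0+q_i(n+m)-q_i(n)$. For given $m$ the vector $(e_0,\ldots,e_{r-1})$ takes at most $2^r$ values, and $-e_0$ is $\fl{c_rm}$ or $\fl{c_rm}+1$. The fibres of $m\mapsto\fl{c_rm}$ have bounded size. By induction, the square of the left side of the lemma is thus at most
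$$\frac{C'}H\sum_{|h|\le|c_r|H+2}\nn{f\cdot T^hf}_r .$$
By H\"older's inequality, the upper limit of this as $H\to\infty$ is at most $C''\nn f_{r+1}^2$.
\end{proof}

The next lemma says that, for most shifts, a reduction at a nonlinear iterate creates no bounded iterate.

\begin{lem}\label{lem-nondeg}
Let $q,u$ be generalized polynomials on $\Z$, and let $E\subset\Z$. Assume that there is no $c\in\R$ for which $q(n)-cn$ is bounded on a positive subset of $E$. Then there are sets $S_m\subset\Z$, $m\in\Z$, such that:
\begin{enumerate}
\item for each $m$, the function $n\mapsto q(n)+u(n+m)$ is unbounded on every positive set disjoint from $S_m$;
\item the function $m\mapsto\nu(E\cap S_m)$ has mean zero.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with a remark on any expansion \eqref{eq-exp}. For every $R>0$,
\begin{equation}\label{eq-growth}
\Big\{n:\Big|\sum_jb_j(n)n^j\Big|\le R\ \text{ and }\ b_j(n)\ne0\text{ for some }j\ge1\Big\}\ \text{ has density zero.}
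\end{equation}
Indeed, for each $\ep>0$ all but finitely many $n$ in this set satisfy $0<|b_j(n)|<\ep$ for some $j$, since otherwise the highest nonzero term would dominate. So \eqref{eq-growth} follows from Lemma \ref{lem-basic}(4).

Write $q(n)=\sum_ja_j(n)n^j$ and $u(n)=\sum_jb_j(n)n^j$ as in \eqref{eq-exp}. Then $q(n)+u(n+m)=\sum_jB_j(n,m)n^j$, where
$$B_j(n,m)=a_j(n)+\sum_{i\ge j}\binom ijm^{i-j}\,b_i(n+m).$$
Let $S\subset\Z^2$ be the GP-set on which $B_j=0$ for all $j\ge1$, and put $S_m=\{n:(n,m)\in S\}$. For fixed $m$ the $B_j(\cdot,m)$ are bounded generalized polynomials, so (1) follows from \eqref{eq-growth}.

By Lemma \ref{lem-basic}(4), the values which $b_1$ takes with positive density form a finite set $V$. Consider the GP-set
$$E_0=\{n:\ -a_1(n)\in V\ \text{ and }\ a_j(n)=0\text{ for all }j\ge2\}.$$
It is a finite union of sets on each of which $q(n)=cn+O(1)$ for some $c$. Hence $\nu(E\cap E_0)=0$.

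Fix $n$, and suppose that $\{m:(n,m)\in S\}$ is positive. Apply \eqref{eq-growth} to $B_1(n,m)$ as a function of $m$. It shows that $b_i(n+m)=0$ for all $i\ge2$, for every $m$ in this set outside a set of density zero. For these $m$ the equations $B_j(n,m)=0$ say that $a_j(n)=0$ for $j\ge2$ and that $b_1(n+m)=-a_1(n)$. Therefore $n\in E_0$.

It follows that the GP-set $S'=S\setminus(E_0\times\Z)$ satisfies $\nu_n\nu_m1_{S'}(n,m)=0$. As $S'$ has a density, that density is zero. So $\nu'_m\nu_n1_{S'}(n,m)=0$ for every invariant mean $\nu'$. Since $\nu(E\cap S_m)\le\nu_n1_{S'}(n,m)$, this gives (2).
\end{proof}

\subsection{The characteristic factor}

Integer valued generalized polynomials $p_0,\ldots,p_\ell$ are {\em essentially distinct} if $\{n:p_i(n)-p_j(n)=c\}$ has density zero for all $i\ne j$ and $c\in\Z$.

\begin{thm}\label{thm-char}
Let $p_0=0,p_1,\ldots,p_\ell$ be essentially distinct integer valued generalized polynomials on $\Z$. There is $s\in\N$ such that, for every ergodic system $(X,\mu,T)$ and all $f_1,\ldots,f_\ell\in L^\infty(\mu)$,
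$$\lim_{N\to\infty}\E_{n\in\Phi_N}\prod_{i=1}^\ell T^{p_i(n)}f_i=\lim_{N\to\infty}\E_{n\in\Phi_N}\prod_{i=1}^\ell T^{p_i(n)}\E(f_i|\ZZ_s)$$
in $L^2(\mu)$, for every F{\o}lner sequence $(\Phi_N)$. In particular, if $T$ is weakly mixing, the limit is $\prod_{i=1}^\ell\int f_i\,d\mu$.
\end{thm}

\begin{proof}
The limits exist by Theorem \ref{thm-main}. Let $f_0,\ldots,f_\ell$ be bounded by $1$, and suppose that
\begin{equation}\label{eq-nonzero}
\nu_n\int\prod_{i=0}^\ell T^{p_i(n)}f_i\,d\mu\ne0 .
\end{equation}
By Theorem \ref{thm-HK} and multilinearity, it suffices to show that $\nn{f_i}_{s+1}>0$ for every $i$, with $s$ depending only on $p_1,\ldots,p_\ell$. After subtracting $p_i$ from all the iterates and relabelling, we need only treat $f=f_0$.

\medskip
\noindent{\bf Step 1}: Degrees.

\medskip
Let $\RR_k$ be the vector space of all functions $R(n,y(n))$, where $y$ is a scheme and $R$ is a real polynomial of weighted degree at most $k$. Then $\RR_0$ consists of the constants. The space $\RR_1$ contains the functions $cn$, and each of its elements has the form $cn+O(1)$.

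For a generalized polynomial $u$ and a positive set $E$, let $\deg_Eu$ be the least $k\ge0$ such that $u$ differs on $E$ from an element of $\RR_k$ by a bounded function. This degree does not increase when $E$ shrinks, and $\deg_E(u\pm u')\le\max(\deg_Eu,\deg_Eu')$. Call a finite family of generalized polynomials {\em stable} on $E$ if the degrees of the differences of its members are the same on all positive subsets of $E$. Since degrees are nonnegative integers, any finite family is stable on some positive subset of a given positive set.

A {\em configuration} consists of a positive set $E$, a finite set $\Q\ni0$ of integer valued generalized polynomials, and functions $(F_p)_{p\in\Q}$ bounded by $1$, such that:
\begin{itemize}
\item[(a)] $\Q$ is stable on $E$, and $\rho(p,q):=\deg_E(p-q)\ge1$ for distinct $p,q\in\Q$;
\item[(b)] $F_0=f$ and $\displaystyle\inf_{n\in E}\Big|\int\prod_{p\in\Q}T^{p(n)}F_p\,d\mu\Big|>0$.
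\end{itemize}
By \eqref{eq-nonzero} and essential distinctness there is a configuration with $\Q=\{p_0,\ldots,p_\ell\}$. Its diameter is bounded in terms of $p_1,\ldots,p_\ell$ alone.

We regard $\Q$ as a position of the game, with $o=0$. The set $E$ will only shrink, and we keep the family of all iterates met so far stable on it. These iterates, modulo distance zero, form the space $\Omega$. Distances between them never change once they have been defined.

\medskip
\noindent{\bf Step 2}: A move at any $q\in\Q$ with $\rho(q,0)\ge2$ can be answered by a configuration.

\medskip
Put $G_n=1_E(n)\prod_{p\ne q}T^{p(n)-q(n)}F_p$. By (b) we have $\nu_n|\langle F_q,G_n\rangle|>0$. So by \eqref{eq-vdc} the averages of $\gamma(m)=\nu_n|\langle G_n,G_{n+m}\rangle|$ over $|m|<H$ are bounded away from zero.

By stability, $q$ and $E$ satisfy the hypothesis of Lemma \ref{lem-nondeg}. Apply the lemma with $u=p-q$ for each $p\in\Q\setminus\{q\}$, and let $S_m$ be the union of the resulting sets. By part (2) of the lemma we can fix $m$ with $\gamma(m)>\nu(E\cap S_m)$. Then $|\langle G_n,G_{n+m}\rangle|$ is bounded away from zero on some positive set
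$$E'\subset\big(E\cap(E-m)\big)\setminus S_m .$$
For $p\in\Q\setminus\{q\}$ put $p'(n)=q(n)+(p-q)(n+m)$. For $n\in E'$ we have
\begin{equation}\label{eq-new}
\langle G_n,G_{n+m}\rangle=\int\prod_{p\ne q}T^{p(n)}F_p\cdot T^{p'(n)}F_p\,d\mu .
\end{equation}

Let $k=\rho(p,q)\ge1$, and let $U\in\RR_k$ differ from $p-q$ by a bounded function on $E$. Then
$$p'(n)-p(n)=U(n+m)-U(n)+O(1)\quad\text{on }E'.$$
Shrink $E'$ to a positive set on which the carry at $(n,m)$ of a scheme defining $U$ is constant. By Lemma \ref{lem-shift} we then have $\deg_{E'}(p'-p)\le k-1$. Do this for every $p\ne q$, and shrink $E'$ again so that all iterates met so far are stable on it. Now \eqref{eq-game} holds.

If two iterates in \eqref{eq-new} are at distance zero, their difference is bounded and integer valued on $E'$. After shrinking $E'$ it is constant, and the two factors can be merged into one. By Lemma \ref{lem-nondeg}(1), no $p'$ is at distance zero from $0$. So the function attached to $0$ is still $f$, and we have a configuration for the new position.

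\medskip
\noindent{\bf Step 3}: Conclusion.

\medskip
By Lemma \ref{lem-game} with $k=1$ we reach a configuration in which $\rho(p,0)=1$ for all nonzero $p\in\Q$. Moreover $|\Q|\le s+1$, where $s$ depends only on $p_1,\ldots,p_\ell$. Each nonzero $p\in\Q$ satisfies $p(n)=c_pn+O(1)$ on $E$, with $c_p\ne0$. Shrink $E$ so that each $p(n)-\fl{c_pn}$ is constant on it, and absorb these constants into the functions $F_p$. Now (b) and Lemma \ref{lem-lin} give $\nn f_{s+1}\ge\nn f_{|\Q|}>0$.
\end{proof}

\subsection{Recurrence}

Consider the smallest class of functions $\Z^d\to\Z$ which contains the coordinates, is closed under sums, differences and products, and contains $\fl{a_1p_1+\cdots+a_kp_k+\frac12}$, for all real $a_i$, whenever it contains $p_1,\ldots,p_k$. We call its members {\em admissible}; they belong to the class of that name in \cite{BHM, BM10, ZK14}. A generalized polynomial sequence is admissible if its exponents are.

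For generalized polynomial sequences $g_1,\ldots,g_\ell$ in a nilpotent group of measure preserving transformations of $(X,\mu)$, write
$$c_A(n)=\int1_A\prod_{i=1}^\ell g_i(n)1_A\,d\mu .$$

\begin{thm}\cite{ZK14}\label{thm-ZK}
Suppose that $g_1,\ldots,g_\ell$ are admissible and $\mu(A)>0$. Then for every sequence $(n_k)$ in $\Z^d$ there is a finite nonempty set $\alpha\subset\N$ such that $c_A(\sum_{k\in\alpha}n_k)>0$.
\end{thm}

\begin{prop}\label{prop-pos}
Under the same hypotheses, the mean of $c_A$ exists and is positive.
\end{prop}

\begin{proof}
The mean exists by Theorem \ref{thm-main}. Suppose it is zero. Then for each $\ep>0$ the set $\{n:c_A(n)<\ep\}$ contains infinitely many translates of every finite set. Write $n_\alpha=\sum_{k\in\alpha}n_k$. We can choose $n_1,n_2,\ldots$ in turn so that $c_A(n_\alpha)<4^{-k}\mu(A)$ whenever $\max\alpha=k$. Then $\sum_\alpha c_A(n_\alpha)\le\mu(A)/2$. Remove from $A$, for every $\alpha$, the set on which $\prod_ig_i(n_\alpha)1_A=1$. The remaining set $A'$ has positive measure, and $c_{A'}(n_\alpha)=0$ for all $\alpha$. This contradicts Theorem \ref{thm-ZK}.
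\end{proof}

The argument of \cite[Section 4]{GHSY} for arithmetic progressions now applies to generalized polynomials.

\begin{thm}\label{thm-top}
Let $p_0=0,p_1,\ldots,p_\ell$ be admissible and essentially distinct generalized polynomials on $\Z$, and let $s$ be as in Theorem \ref{thm-char}. Let $T$ be a homeomorphism of a compact metric space $X$, and let $\mu$ be an ergodic measure with disintegration $\mu=\int\mu_z\,d\mu_s(z)$ over $Z_s$. If $(x_0,\ldots,x_\ell)$ lies in the support of the measure
$$\int_{Z_s}\mu_z\times\cdots\times\mu_z\,d\mu_s(z)$$
on $X^{\ell+1}$, then for all open neighbourhoods $U_i$ of $x_i$ the set
$$\{n\in\Z:\ U_0\cap T^{-p_1(n)}U_1\cap\cdots\cap T^{-p_\ell(n)}U_\ell\ne\emptyset\}$$
is syndetic.
\end{thm}

\begin{proof}
By hypothesis $\int\prod_{i=0}^\ell\E(1_{U_i}|\ZZ_s)\,d\mu>0$. So there is $a>0$ such that the set $A$ on which all these conditional expectations exceed $a$ has positive measure. By Theorem \ref{thm-char}, the mean of $\mu(\bigcap_{i=0}^\ell T^{-p_i(n)}U_i)$ equals the mean of
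$$\int\prod_{i=0}^\ell T^{p_i(n)}\E(1_{U_i}|\ZZ_s)\,d\mu\ \ge\ a^{\ell+1}\mu\Big(\bigcap_{i=0}^\ell T^{-p_i(n)}A\Big).$$
This mean is positive by Proposition \ref{prop-pos}. As it is the same along all F{\o}lner sequences, the complement of the set in question cannot contain arbitrarily long intervals.
\end{proof}

\section{An example}\label{sec-ex}

For ordinary polynomials the theorems of \cite{W, ZK16} come with a uniform metastability bound. Given the F{\o}lner sequence, the degrees and the number of functions, the averages are nearly constant on some long range of $N$ below a bound which does not depend on the coefficients. In this section we show that generalized polynomials admit no such bound, and that the exceptional set in Proposition \ref{prop-slice} can meet the support of $\lambda$.

\begin{exam}
\begin{enumerate}
\item There are a system $(X,\mu,T)$, a function $f$ with $|f|=1$ and a F{\o}lner sequence $(\Phi_N)$ in $\Z$ such that, for every $\ep>0$,
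$$\E_{n\in\Phi_N}T^{\fl{\ep n}}f=(-1)^Nf\quad\text{for all }N<1/\ep .$$
\item There is a nil-colouring $K$ of $\Z\times\Z$ such that, for any $\lambda$ as in Subsection \ref{sub-slice}, the function $K_\omega$ has no mean for some $\omega$ in the support of $\lambda$.
\end{enumerate}
\end{exam}

\begin{proof}
(1) Let $X=\{-1,1\}$ with the uniform measure, $Tx=-x$ and $f(x)=x$. Take $\Phi_N=\{0,\ldots,N\}$ for even $N$ and $\Phi_N=\{-N,\ldots,-1\}$ for odd $N$. If $N<1/\ep$, then $\fl{\ep n}$ equals $0$ on the former sets and $-1$ on the latter.

(2) Let $\alpha$ be irrational and $K(n,m)=\big\lfloor\{\alpha nm\}+\frac12\big\rfloor$. This is the indicator function of a GP-set. For $0<\ep<1$, the closure in $\beta I$ of
$$I_\ep=\{(r,m)\in I:0<\{\alpha m\}<\ep\}$$
has $\lambda$-measure $\ep$, so it meets the support of $\lambda$. By compactness, some $\omega$ in that support contains all the sets $I_\ep$. Along $\omega$ the number $\{\alpha nm\}$ tends to $0$ if $n\ge0$, and to $1$ if $n<0$. Thus $K_\omega$ is the indicator function of the negative integers, which has no mean.
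\end{proof}

\end{document}
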